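\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lm}{\lambda}
\newcommand{\gm}{\gamma}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\dd}{\,\mathrm d}

\title{On the band lengths of Hill's operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.}
The spectrum of a Schr\"odinger operator on the line with a real periodic potential consists of bands, separated by gaps. In 1984 Garnett and Trubowitz determined which sequences occur as gap lengths and raised the same question for band lengths. We show that the band length sequences of square integrable potentials form a convex set, and we describe this set by sharp linear inequalities, each involving finitely many bands. We also prove that the band lengths determine the spectrum up to translation.

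\tableofcontents

\section{Introduction}\label{sec:intro}

We consider Hill's operator on $L^2(\R)$,
\begin{equation}\label{eq:hill}
-\frac{\mathrm d^2}{\mathrm dx^2}+q(x),\qquad q\in L^2:=L^2(\R/\Z,\R).
\end{equation}
Its periodic and antiperiodic eigenvalues on $[0,1]$, listed together and with multiplicities, form a sequence
\[
\lm_0^+<\lm_1^-\le\lm_1^+<\lm_2^-\le\lm_2^+<\cdots .
\]
For $n\ge1$ the $n$th band, the $n$th gap, and their lengths are
\[
B_n:=[\lm_{n-1}^+,\lm_n^-],\qquad G_n:=[\lm_n^-,\lm_n^+],\qquad
\alpha_n:=\lm_n^--\lm_{n-1}^+,\qquad \gm_n:=\lm_n^+-\lm_n^- .
\]
The spectrum of \eqref{eq:hill} is the union of the bands. We call $q$ an $N$-gap potential if $\gm_m=0$ for all $m>N$, and a finite gap potential if this holds for some $N$.

Garnett and Trubowitz \cite{GT1,GT2} proved that the gap lengths range over all nonnegative sequences in $\ell^2$ and that they determine the spectrum up to translation. In \cite{GT1} they also asked which sequences are band lengths. These are far from independent. For instance $\alpha_n\le(2n-1)\pi^2$, and equality for a single $n$ forces $q$ to be constant. Our purpose is to answer the question and to prove the corresponding uniqueness theorem.

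The results are best expressed in terms of the alternating sums
\begin{equation}\label{eq:A}
A_n:=\alpha_n-\alpha_{n-1}+\dots+(-1)^{n-1}\alpha_1,\qquad A_0:=0 .
\end{equation}
They carry the same information as the band lengths, since $\alpha_n=A_n+A_{n-1}$. For $q=0$ one has $A_n=n\pi^2$.

The coefficients of our inequalities are periods of normalized differentials. Let $p$ be a finite gap potential and $n\ge1$. By Proposition \ref{prop:diff} below there is exactly one real entire function $h_n$ such that
\begin{equation}\label{eq:class}
h_n(\lm)=O\big(|\lm|^{-3/2}e^{|\mathrm{Im}\sqrt\lm|}\big)\ \text{ as }|\lm|\to\infty,
\qquad h_n(\lm_m^\pm)=0\ \text{ for all large }m,
\end{equation}
and
\begin{equation}\label{eq:norm}
\int_{B_m}\mathrm dh_n=\delta_{m,n}+\delta_{m,n+1},\qquad m\ge1 .
\end{equation}
It is obtained from the discriminant of $p$ by solving a finite linear system. We set
\begin{equation}\label{eq:kappa}
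\kappa_{nm}(p):=\Big|\int_{G_m}\mathrm dh_n\Big|,\qquad m\ge1 .
\end{equation}
In these formulas eigenvalues, bands and gaps are those of $p$. In particular $\kappa_{nm}(p)=0$ whenever $\gm_m(p)=0$. Our first result characterizes the band lengths.

\begin{thm}\label{thm:char}
Let $(\alpha_n)_{n\ge1}$ be a real sequence and define $A_n$ by \eqref{eq:A}. There is a potential in $L^2$ with band lengths $(\alpha_n)_{n\ge1}$ if and only if the following conditions hold.
\begin{itemize}
\item[\rm(C1)] $A_n>0$ for all $n\ge1$.
\item[\rm(C2)] $\sum_{n\ge1}\big(\alpha_n-(2n-1)\pi^2\big)^2<\infty$.
\item[\rm(C3)] For every finite gap potential $p$ and every $n$ with $\gm_n(p)=0$,
\begin{equation}\label{eq:ineq}
2\big(A_n-A_n(p)\big)\le\sum_{m\ge1}\kappa_{nm}(p)\big(A_m-A_m(p)\big).
\end{equation}
\end{itemize}
In particular, the set of all band length sequences is convex, and the corresponding set of sequences $(A_n)_{n\ge1}$ contains the termwise maximum of any two of its elements.
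\end{thm}

\begin{rem}
Each inequality \eqref{eq:ineq} involves finitely many band lengths and is an equality for those of $p$. Its coefficients are finite gap data and in general not elementary. A description by finitely many linear inequalities is impossible already for the first two bands: the proof of Lemma \ref{lem:local} shows that for $N\ge2$ the boundary of the set of possible $(\alpha_1,\dots,\alpha_N)$ contains strictly convex hypersurfaces. They are traced out by the $N$-gap potentials with one of the first $N$ gaps closed, and \eqref{eq:ineq} describes their tangent half spaces.
\end{rem}

The second result concerns uniqueness, reconstruction and stability.

\begin{thm}\label{thm:unique}
Two potentials in $L^2$ with the same band lengths have the same spectrum up to translation. More precisely, the following holds for any $q\in L^2$.
\begin{itemize}
\item[\rm(i)] For every $N\ge1$ there is an $N$-gap potential whose first $N$ band lengths are $\alpha_1(q),\dots,\alpha_N(q)$. Its sequence $\gm^N$ of gap lengths is uniquely determined by these $N$ numbers.
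\item[\rm(ii)] One has $\gm_n^{N+1}\le\gm_n^N$ for $n\le N$, and $\gm^N\to(\gm_n(q))_{n\ge1}$ in $\ell^2$ as $N\to\infty$.
\item[\rm(iii)] If $\tilde q\in L^2$ and $A_1(q),A_n(q),A_1(\tilde q),A_n(\tilde q)\ge\delta>0$, then
\[
|\gm_n(q)-\gm_n(\tilde q)|\le C(n,\delta)\,\sup_{m\ge1}\frac{|A_m(q)-A_m(\tilde q)|}{\min(A_m(q),A_m(\tilde q))}.
\]
\end{itemize}
\end{thm}

If finitely many bands are prescribed and the period is left free, the answer becomes elementary. The bands of an $L$-periodic potential are defined as above, with $[0,L]$ in place of $[0,1]$.

\begin{cor}\label{cor:period}
Real numbers $\alpha_1,\dots,\alpha_N$ are the first $N$ band lengths of a real, locally square integrable, $L$-periodic potential for some $L>0$ if and only if $A_1,\dots,A_N$ are positive. In this case the admissible values of $L$ form an interval $(0,L_*]$.
\end{cor}

\medskip\noindent
{\em Comments:} The proofs rest on the location of the zeros of $h_n'$. The normalization \eqref{eq:norm} forces a zero in each band other than $B_n$ and $B_{n+1}$, and the growth condition leaves no room for any further zero. Hence the sign of $h_n'$ is known on every gap. We insert $h_n$ into a trace identity for the periodic and antiperiodic eigenvalues. The first variation of this identity gives the Jacobian of the gap lengths with respect to the $A_m$, including the signs of its entries. The second variation is a sum of squares and yields convexity. A third identity gives bounds that do not depend on the number of open gaps, which allows us to pass to general potentials. The inverse function theorem is of no direct use for this last step. Indeed, near $q=0$ one has $(2n-1)\pi^2-\alpha_n=(\gm_{n-1}+\gm_n)/2$ to first order (with $\gm_0:=0$), and this linear map of $\ell^2$ does not have closed range.

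The spectra of Hill's operators were parametrized by Marchenko and Ostrovskii \cite{MO} through conformal maps onto comb domains. The parametrization by gap lengths of \cite{GT1,GT2} was developed further by Kargaev and Korotyaev \cite{KK} and by Korotyaev \cite{K}. It is the only deep result which we use. On band lengths the closest earlier work is \cite{GT1}. The bound $\alpha_n\le(2n-1)\pi^2$ is found there and in Moser's paper \cite{Mo}, and the use of alternating sums, with the refinement $A_n\le n\pi^2$, also goes back to \cite{GT1}. This refinement is the case $p=0$ of \eqref{eq:ineq}. We did not have the text of \cite{GT1} at hand, and we claim no priority for the bounds $0<A_n\le n\pi^2$ or for uniqueness within the class of $N$-gap spectra. To the best of our knowledge, the characterization, the convexity, and the uniqueness for general potentials are new.

Differentials on curves of infinite genus whose zeros are confined by vanishing periods were used by McKean and Trubowitz \cite{MT}, by Kappeler and P\"oschel \cite{KP}, and for the sinh-Gordon equation by Kappeler and Widmer \cite{KW}. The technique of playing such forced zeros against a growth bound is taken from these works. There the normalization refers to cycles around the gaps, whereas ours refers to the bands. The trace identity is an analogue of the power sum identities for the endpoints of polynomial preimages of an interval, see \cite[Theorem 2.5]{SS}. The passage from local to global convexity is the argument of Tietze and Nakajima, in the form for maps discussed in \cite{BK}.

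\medskip\noindent
{\em Organisation:} Section \ref{sec:setup} collects the known facts on which we rely. In Section \ref{sec:diff} we prove the trace identities and construct the functions $h_n$. Section \ref{sec:var} contains the variational formulas and the a priori estimates. In Section \ref{sec:finite} we treat finitely many bands, and in Section \ref{sec:proofs} we prove the results stated above. Two auxiliary lemmas, on zeros of entire functions and on convexity, are proved in the appendices.

\section{Setup}\label{sec:setup}

For the standard facts in this section see \cite{MW,PT,KP}. Put $E(\lm):=e^{|\mathrm{Im}\sqrt\lm|}$. A prime denotes the derivative in $\lm$. The discriminant $\Delta(\lm,q)$ is half the trace of the monodromy matrix of $-y_{xx}+qy=\lm y$. It is entire in $\lm$ and in the complex potential $q$, and
\begin{equation}\label{eq:Delta}
\Delta=\cos\sqrt\lm+O\big(|\lm|^{-1/2}E(\lm)\big),\qquad
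\Delta'=-\frac{\sin\sqrt\lm}{2\sqrt\lm}+O\big(|\lm|^{-1}E(\lm)\big),
\end{equation}
uniformly on bounded sets of complex square integrable potentials. For real $q$ the zeros of $\Delta^2-1$, with multiplicities, are the numbers $\lm_m^\pm$, and
\begin{equation}\label{eq:asym}
\Delta(\lm_m^\pm)=(-1)^m,\qquad \Big(\lm_m^\pm-m^2\pi^2-\int_0^1q\dd x\Big)_{m\ge1}\in\ell^2 .
\end{equation}
Let $C_M$ be the circle $|\lm|=r_M:=(M+\frac12)^2\pi^2$. On $C_M$ one has $|\sin\sqrt\lm|\ge E(\lm)/4$. Hence
\begin{equation}\label{eq:lower}
|\Delta^2-1|\ge E^2/32\quad\text{on }C_M
\end{equation}
for all large $M$, uniformly on bounded sets of complex potentials.

Denote by $\mu_n$, $n\ge1$, the Dirichlet eigenvalues and by $\nu_n$, $n\ge0$, the Neumann eigenvalues on $[0,1]$. They are real analytic functions of $q$. If $q$ is even, then $\lm_0^+=\nu_0$ and $\{\lm_n^-,\lm_n^+\}=\{\mu_n,\nu_n\}$ for $n\ge1$.

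\begin{thm}[\cite{GT1,GT2}, see also \cite{KK,K}]\label{thm:GT}
The map $q\mapsto(\mu_n-\nu_n)_{n\ge1}$ is a real analytic diffeomorphism from the space of even potentials in $L^2$ with mean zero onto the real space $\ell^2$. Any two potentials in $L^2$ with the same gap lengths have the same eigenvalues $\lm_m^\pm$ up to a common translation.
\end{thm}

For $\gm\in\ell^2$ let $q_\gm$ be the preimage of $\gm$ under this map, and put
\begin{equation}\label{eq:branches}
\lm_0^+(\gm):=\nu_0(q_\gm),\qquad \lm_n^-(\gm):=\nu_n(q_\gm),\qquad \lm_n^+(\gm):=\mu_n(q_\gm).
\end{equation}
These functions, and the functions $\alpha_n(\gm)$, $A_n(\gm)$ formed from them, are real analytic on $\ell^2$. On the cone $\ell^2_+$ of nonnegative sequences the notation agrees with that of Section \ref{sec:intro}. By Theorem \ref{thm:GT}, every potential with gap lengths $\gm\in\ell^2_+$ has band lengths $\alpha_n(\gm)$. We regard $\R^N$ as a subspace of $\ell^2$ and set
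\[
X_N:=[0,\infty)^N,\qquad F_N:\R^N\to\R^N,\quad \gm\mapsto(A_1(\gm),\dots,A_N(\gm)).
\]
The truncation $(\gm_1,\dots,\gm_N,0,\dots)$ of $\gm\in\ell^2$ is denoted by $\gm^{[N]}$. Inequalities between vectors are meant componentwise.

Finally, for any sequence $x=(x_0^+,x_1^-,x_1^+,x_2^-,\dots)$ we write
\[
A_n[x]:=\sum_{m=1}^n(-1)^{n-m}(x_m^--x_{m-1}^+),\qquad
\cS_M(x):=x_0^++\sum_{m=1}^M(-1)^m(x_m^-+x_m^+),
\]
and $\cS(x):=\lim_{M\to\infty}\cS_M(x)$ if the limit exists. Regrouping the terms gives
\begin{equation}\label{eq:regroup}
\cS_M(x)=\sum_{m=1}^M(-1)^m(x_m^--x_{m-1}^+)+(-1)^Mx_M^+=(-1)^M\big(A_M[x]+x_M^+\big).
\end{equation}
The sequence of eigenvalues is denoted by $\bl$, so that $A_n=A_n[\bl]$. Functions and products of sequences are taken termwise.

\section{Normalized differentials}\label{sec:diff}

In this section $\gm\in X_N$ is fixed, and eigenvalues, bands and gaps are those of $q_\gm$. Let $\mathcal H$ be the space of real entire functions satisfying \eqref{eq:class}.

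\begin{prop}\label{prop:diff}
For every $n\ge1$ there is a unique $h_n\in\mathcal H$ satisfying \eqref{eq:norm}. Its derivative $g_n:=h_n'$ has one simple zero $\sigma_m$ in the interior of each band $B_m$ with $m\ne n,n+1$, and no other zeros in $\C$. Moreover, with $G_0:=\{\lm_0^+\}$,
\begin{equation}\label{eq:signs}
g_n>0\ \text{ on }B_n\cup G_n\cup B_{n+1},\qquad
(-1)^{m-n+1}g_n>0\ \text{ on }G_m,\quad m\ge0,\ m\ne n .
\end{equation}
\end{prop}

The growth condition in \eqref{eq:class} is invariant under translations of $\lm$. Thus the proposition applies to every finite gap potential $p$, and $\kappa_{nm}(p)$ depends only on the gap lengths of $p$.

The proof uses two lemmas. By a \emph{variation} we mean a family $q_t=q_{\gm(t)}+ct$, where $c\in\R$ and $t\mapsto\gm(t)\in\R^N$ is real analytic near $0$ with $\gm(0)=\gm$. Its eigenvalues are labelled as $\lm_m^\pm(t):=\lm_m^\pm(\gm(t))+ct$, see \eqref{eq:branches}. Dots denote derivatives in $t$ at $t=0$.

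\begin{lem}\label{lem:trace}
For any $h\in\mathcal H$ and any variation,
\begin{gather}
\cS\big(h(\bl)\dot\bl\big)=0,\qquad \cS\big(h(\bl)\ddot\bl+h'(\bl)\dot\bl^2\big)=0,\label{eq:tr12}\\
\cS\big(h(\bl)\bl\big)=\sum_{m\ge1}(-1)^m\int_{B_m}\lm\,h'(\lm)\dd\lm .\label{eq:tr0}
\end{gather}
\end{lem}

\begin{proof}
The family $q_t$ extends to a bounded holomorphic family of complex potentials on a disc $|t|<2\varepsilon$, and \eqref{eq:lower} holds there for all large $M$. By \eqref{eq:asym} and continuity in $t$, for such $M$ and real $t$ the circle $C_M$ encloses exactly the eigenvalues with index $m\le M$. The function $2\Delta'/(\Delta^2-1)$ is the logarithmic derivative of $(\Delta-1)/(\Delta+1)$. Hence for any primitive $H$ of $h$,
\begin{equation}\label{eq:residue}
\cS_M\big(H(\bl(t))\big)=\frac1{2\pi i}\oint_{C_M}H\,\frac{2\Delta'}{\Delta^2-1}\dd\lm ,\qquad \Delta=\Delta(\lm,q_t).
\end{equation}
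Since $\partial_t\frac{\Delta'}{\Delta^2-1}=\partial_\lm\frac{\partial_t\Delta}{\Delta^2-1}$, an integration by parts gives
\[
\frac{\mathrm d}{\mathrm dt}\cS_M\big(H(\bl(t))\big)=-\frac1{2\pi i}\oint_{C_M}h\,\frac{2\,\partial_t\Delta}{\Delta^2-1}\dd\lm .
\]
By \eqref{eq:Delta} and Cauchy's estimate, $\partial_t\Delta=O(|\lm|^{-1/2}E)$ for $|t|<\varepsilon$. So the right hand side is holomorphic and $O(r_M^{-1})$ on this disc. Its value and its derivative at $t=0$ therefore tend to zero as $M\to\infty$. This is \eqref{eq:tr12}.

Now take $t=0$ and $r=r_M$, and choose the primitive $H$ with $H(r)=0$. For $0\le\varphi\le\theta\le\pi$ concavity of the sine gives $\sin\frac\theta2-\sin\frac\varphi2\ge1-\cos\frac{\theta-\varphi}2$. Integrating $h$ along the shorter arc of $C_M$ from $r$ to $\lm$, we obtain
\[
|H(\lm)|\le Cr^{-1/2}E(\lm)\int_0^\pi e^{-\sqrt r\,(1-\cos(s/2))}\dd s\le C'r^{-3/4}E(\lm),\qquad\lm\in C_M .
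\]
By \eqref{eq:Delta} and \eqref{eq:lower} the integral in \eqref{eq:residue} is then $O(r^{-1/4})$. Also $H(\lm_M^+)=O(r^{-1})$, because $|r-\lm_M^+|=O(r^{1/2})$. Thus \eqref{eq:regroup} yields
\[
\sum_{m\ge1}(-1)^m\int_{B_m}h\dd\lm=0 .
\]
On the other hand, $h(\lm_M^+)=0$ for large $M$, so that by \eqref{eq:regroup}
\[
\cS_M\big(h(\bl)\bl\big)=\sum_{m=1}^M(-1)^m\int_{B_m}(h+\lm h')\dd\lm .
\]
Together these identities prove \eqref{eq:tr0}.
\end{proof}

\begin{lem}\label{lem:abel}
Let $h\in\mathcal H$ and suppose that $I_m:=\int_{B_m}\mathrm dh$ vanishes for $m\ne n,n+1$. Then for any sequence $x$,
\[
(-1)^{n+1}\cS\big(h(\bl)x\big)=I_n\big(A_n[x]-x_n^-\big)+I_{n+1}\big(A_n[x]+x_n^+\big)
+\sum_{m=1}^N(-1)^{m-n}A_m[x]\int_{G_m}\mathrm dh .
\]
\end{lem}

\begin{proof}
By \eqref{eq:regroup}, the partial sum of $x_0^+-x_1^--x_1^++x_2^-+\cdots$ which ends with $x_m^-$ equals $(-1)^mA_m[x]$. The one which ends with $x_{m-1}^+$ is $\cS_{m-1}(x)$. As $h(\bl)$ has finitely many nonzero terms, summation by parts gives
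\[
\cS\big(h(\bl)x\big)=-\sum_{m\ge1}\cS_{m-1}(x)I_m-\sum_{m\ge1}(-1)^mA_m[x]\int_{G_m}\mathrm dh .
\]
Now insert $\cS_{n-1}(x)=(-1)^n(A_n[x]-x_n^-)$ and $\cS_n(x)=(-1)^n(A_n[x]+x_n^+)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diff}]
Choose $K>\max(n,N)$. The entire function
\[
\frac{1-\Delta^2(\lm)}{(\lm-\lm_0^+)\prod_{1\le m<K}(\lm-\lm_m^-)(\lm-\lm_m^+)}
\]
is positive in the interior of $B_K$, and its zeros are double zeros at $\lm_m^-=\lm_m^+$, $m\ge K$. It is therefore the square of a real entire function $\Pi$, and $\Pi=O(|\lm|^{1/2-K}E)$ by \eqref{eq:Delta}. For every real polynomial $P$ of degree at most $K-2$, the function $h=P\Pi$ belongs to $\mathcal H$ and has $I_m=0$ for $m>K$. The conditions
\[
I_m=0,\qquad 1\le m\le K,\quad m\ne n,n+1,
\]
are $K-2$ homogeneous linear equations for the $K-1$ coefficients of $P$. Let $P\ne0$ be a solution. Then $h$ is not constant, and by Rolle's theorem $h'$ has a zero in the interior of each $B_m$, $m\ne n,n+1$. By \eqref{eq:asym} and Lemma \ref{lem:jensen}, these zeros are simple and there are no others. In particular $I_n\ne0$.

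For the variation $q_t=q_\gm+t$ all terms of $\dot\bl$ equal $1$, and $A_m[\dot\bl]=0$. Hence \eqref{eq:tr12} and Lemma \ref{lem:abel} give $I_{n+1}=I_n$. So $h_n:=h/I_n$ satisfies \eqref{eq:norm}, and \eqref{eq:signs} follows by counting the zeros between $G_m$ and $G_n$.

The difference of two solutions has $I_m=0$ for all $m$. If it were not constant, the argument above would give $I_n\ne0$. So it is constant, and it vanishes by \eqref{eq:class}.
\end{proof}

\section{Variational formulas and a priori estimates}\label{sec:var}

For $\gm\in X_N$ define the $N\times N$ matrix $\cM=\cM(\gm)$ by
\[
\cM_{nn}:=2+\kappa_{nn},\qquad \cM_{nm}:=-\kappa_{nm}\quad(m\ne n),
\]
where $\kappa_{nm}=\kappa_{nm}(q_\gm)$. In this section $A$ and $A[x]$ stand for the vectors with components $A_n$ and $A_n[x]$, $1\le n\le N$. Lemma \ref{lem:abel} and the signs \eqref{eq:signs} show that
\begin{equation}\label{eq:key}
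(-1)^{n+1}\cS\big(h_n(\bl)x\big)=x_n^+-x_n^-+\big(\cM A[x]\big)_n,\qquad 1\le n\le N .
\end{equation}

\begin{prop}\label{prop:var}
Let $\gm\in X_N$ and $1\le n\le N$.
\begin{itemize}
\item[\rm(i)] For any variation, $\dot\gm=-\cM\dot A$. Hence $\cM$ is invertible and $\mathrm dF_N(\gm)=-\cM^{-1}$.
\item[\rm(ii)] For any variation with $\dot\lm_n^-=\dot\lm_n^+=0$,
\[
\ddot\gm_n=-(\cM\ddot A)_n-\sum|g_n(\lm_m^\pm)|\,(\dot\lm_m^\pm)^2,
\]
where the sum runs over all terms of $\bl$.
\item[\rm(iii)] One has
\begin{equation}\label{eq:dom}
(\cM A)_n\ge\frac{\alpha_n}{n+1},\qquad 1+\kappa_{nn}\le\Big(1+\frac{\gm_n}{\alpha_n}\Big)^n .
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
For (i) and (ii) take $x=\dot\bl$ and $x=\ddot\bl$ in \eqref{eq:key} and use \eqref{eq:tr12}. In (ii) note that $(-1)^{m+n+1}g_n(\lm_m^\pm)=|g_n(\lm_m^\pm)|$ for $m\ne n$, while the terms with $m=n$ vanish by assumption.

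(iii) Take $x=\bl$ in \eqref{eq:key} and use \eqref{eq:tr0}. For $m\ne n,n+1$ we have $\int_{B_m}\lm g_n\dd\lm=\int_{B_m}(\lm-\sigma_m)g_n\dd\lm$. The last integrand has the sign of $g_n(\lm_m^-)$, which is $(-1)^{m-n+1}$. Since $g_n$ has integral $1$ over $B_n$ and over $B_{n+1}$, we get
\begin{equation}\label{eq:MA}
(\cM A)_n=\int_{B_n}(\lm_n^--\lm)g_n\dd\lm+\int_{B_{n+1}}(\lm-\lm_n^+)g_n\dd\lm
+\sum_{m\ne n,n+1}\int_{B_m}|(\lm-\sigma_m)g_n|\dd\lm .
\end{equation}
All terms on the right are positive. The function $g_n$ has order at most $1/2$, so Hadamard's theorem gives
\[
\frac{g_n'(\lm)}{g_n(\lm)}=\sum_{m\ne n,n+1}\frac1{\lm-\sigma_m}\le\frac{n-1}{\lm-\lm_{n-1}^+},\qquad \lm_{n-1}^+<\lm\le\lm_n^+ .
\]
Put $\Phi(s):=h_n(\lm_{n-1}^++s)-h_n(\lm_{n-1}^+)$ for $0<s\le\alpha_n+\gm_n$. The last inequality says that $\Phi'(s)/s^{n-1}$ is nonincreasing. Hence $s\Phi'\le n\Phi$, and $\Phi(s)/s^n$ is nonincreasing as well. As $\Phi(\alpha_n)=1$, it follows that
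\[
1+\kappa_{nn}=\Phi(\alpha_n+\gm_n)\le\Big(1+\frac{\gm_n}{\alpha_n}\Big)^n,\qquad
\int_{B_n}(\lm_n^--\lm)g_n\dd\lm=\int_0^{\alpha_n}\Phi(s)\dd s\ge\frac{\alpha_n}{n+1}.
\]
With \eqref{eq:MA} this proves \eqref{eq:dom}.
\end{proof}

\begin{lem}\label{lem:mono}
On $\ell^2_+$ each $A_n$, $n\ge1$, is positive, and $\gm\le\tilde\gm$ implies $A_n(\gm)\ge A_n(\tilde\gm)$. In particular $0<A_n\le n\pi^2$ and $A_n\le\alpha_n\le(2n-1)\pi^2$.
\end{lem}

\begin{proof}
Let $\gm\in X_N$ and follow the segment from $0$ to $\gm$. At $0$ all components of $A$ are positive. If there were a first point at which some component $A_n$ vanishes, then $(\cM A)_n\le0$ at that point, contrary to \eqref{eq:dom}. Hence $F_N(X_N)\subset(0,\infty)^N$. Now \eqref{eq:dom} gives
\[
\Big(1+\Big(1+\frac{\gm_n}{\alpha_n}\Big)^n\Big)A_n\ge\frac{\alpha_n}{n+1}
\]
on $X_N$ for all $N\ge n$. By continuity this holds on $\ell^2_+$. Since bands have positive length, $A_n>0$ on $\ell^2_+$.

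Next we show that $\cM^{-1}$ has nonnegative entries. Suppose that $\cM y\ge0$ and that $\min_my_m/A_m=y_n/A_n=-b<0$. Then $y+bA\ge0$, with vanishing $n$th component. This gives $0\ge(\cM(y+bA))_n\ge b(\cM A)_n>0$, which is absurd. By Proposition \ref{prop:var}(i), $\partial A_n/\partial\gm_m\le0$ on $X_N$ for $m,n\le N$. Monotonicity on $\ell^2_+$ follows by truncation. The remaining bounds follow from $A_n(0)=n\pi^2$ and $\alpha_n=A_n+A_{n-1}$.
\end{proof}

By monotonicity, upper bounds for the gap lengths reduce to the case of a single open gap.

\begin{lem}\label{lem:apriori}
Let $\gm\in\ell^2_+$ and $n\ge1$.
\begin{itemize}
\item[\rm(i)] $\min(\gm_n,1)\le3\big(n\pi^2-A_n(\gm)\big)$.
\item[\rm(ii)] If $A_1(\gm)\ge\delta>0$, then $\gm_n$ is bounded by a constant depending only on $n$ and $\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $e_n$ be the $n$th unit vector. By Lemma \ref{lem:mono} we may assume that $\gm=se_n\in X_n$ with $s>0$, and in (i) that $s\le1$.

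(i) Along this ray $\kappa_{nm}=0$ for $m\ne n$. So Proposition \ref{prop:var}(i) reads $\mathrm dA_n/\mathrm ds=-1/(2+\kappa_{nn})$. For $s\le1$ it follows that $\alpha_n\ge A_n\ge n\pi^2-\frac12\ge9n$. Then $2+\kappa_{nn}\le1+e^{1/9}<3$ by \eqref{eq:dom}, and hence $A_n\le n\pi^2-s/3$.

(ii) Translate the spectrum so that $\lm_0^+=0$, and put $a:=\lm_n^-$, $b:=\lm_n^+=a+s$. Then $a=\alpha_1+\dots+\alpha_n$, so $\delta\le a\le n^2\pi^2$. The function $\lm(\lm-a)(\lm-b)\Delta'^2/(1-\Delta^2)$ is entire and equals $\frac14\lm^2(1+o(1))$ on the circles $C_M$. It is thus a quadratic polynomial. It has a double zero at a point $\mu\in(a,b)$ where $\Delta'$ vanishes. Therefore
\[
\frac{\Delta'^2}{1-\Delta^2}=\frac{(\lm-\mu)^2}{4\lm(\lm-a)(\lm-b)} .
\]
The integral of $|\Delta'|/\sqrt{1-\Delta^2}$ over each band is $\pi$, so
\[
n\pi=\int_0^a\frac{(\mu-\lm)\dd\lm}{2\sqrt{\lm(a-\lm)(b-\lm)}}\ge\frac{\pi(\mu-a)}{2\sqrt b},
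\qquad\text{that is,}\qquad \mu\le a+2n\sqrt b .
\]
The integral of $\Delta'/\sqrt{\Delta^2-1}$ over $(a,b)$ vanishes. With $\lm=a+s\sin^2\theta$ this gives
\[
\sqrt s\le\int_0^{\pi/2}\lm^{1/2}\dd\theta=\mu\int_0^{\pi/2}\lm^{-1/2}\dd\theta
\le\big(n^2\pi^2+2n\sqrt{n^2\pi^2+s}\,\big)\int_0^{\pi/2}\frac{\mathrm d\theta}{\sqrt{\delta+s\sin^2\theta}} .
\]
The last integral tends to zero as $s\to\infty$. Hence $s$ is bounded in terms of $n$ and $\delta$.
\end{proof}

\section{Finitely many bands}\label{sec:finite}

We now study the set $\cA_N:=F_N(X_N)\subset(0,\infty)^N$, beginning with its local structure.

\begin{lem}\label{lem:local}
Every $\gm\in X_N$ has an open neighborhood $U$ in $\R^N$ such that $F_N$ maps $U$ diffeomorphically onto a ball and $F_N(U\cap X_N)$ is convex.
\end{lem}

\begin{proof}
By Proposition \ref{prop:var}(i), $F_N$ has a real analytic local inverse $\Gamma$ near $A:=F_N(\gm)$ with $\Gamma(A)=\gm$. Let $n\le N$ be an index with $\gm_n=0$, and let $\xi\ne0$ satisfy $\mathrm d\Gamma_n(A)\xi=0$. Consider the variation with $\gm(t)=\Gamma(A+t\xi)$, and choose $c$ so that $\dot\lm_n^-=0$. Since $\dot\gm_n=0$, also $\dot\lm_n^+=0$. Furthermore $\dot A=\xi$ and $\ddot A=0$. Proposition \ref{prop:var}(ii) gives
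\[
\mathrm d^2\Gamma_n(A)(\xi,\xi)=-\sum|g_n(\lm_m^\pm)|\,(\dot\lm_m^\pm)^2<0 .
\]
The inequality is strict because $g_n$ vanishes at none of the points $\lm_m^\pm$, and $\dot\bl=0$ would imply $\xi=0$.

Thus the Hessian of $\Gamma_n$ at $A$ is negative definite on the kernel of $\mathrm d\Gamma_n(A)$. For large $k$ the form $\mathrm d^2\Gamma_n-k\,\mathrm d\Gamma_n\otimes\mathrm d\Gamma_n$ is then negative definite at $A$. So $1-e^{-k\Gamma_n}$ is concave on a small ball $V$ around $A$, and $V\cap\{\Gamma_n\ge0\}$ is convex. Choose $V$ so small that this holds for all $n$ with $\gm_n=0$, and that $\Gamma_n>0$ on $V$ for the other $n$. Then $U:=\Gamma(V)$ has the required properties.
\end{proof}

\begin{prop}\label{prop:finite}
\begin{itemize}
\item[\rm(i)] The set $\cA_N$ is convex and closed in $(0,\infty)^N$, and $F_N:X_N\to\cA_N$ is a homeomorphism.
\item[\rm(ii)] A point $A\in(0,\infty)^N$ belongs to $\cA_N$ if and only if it satisfies \eqref{eq:ineq} for all $N$-gap potentials $p$ and all $n\le N$ with $\gm_n(p)=0$.
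\end{itemize}
\end{prop}

\begin{proof}
(i) By Lemma \ref{lem:apriori}(ii) the map $F_N:X_N\to(0,\infty)^N$ is proper. In view of Lemma \ref{lem:local}, the claim follows from Lemma \ref{lem:TN}.

Let $\Gamma^N:\cA_N\to X_N$ be the inverse map. Being continuous, it agrees near each point with an analytic local inverse of $F_N$. Hence along any segment $A(t)$ in $\cA_N$,
\begin{equation}\label{eq:ode}
\frac{\mathrm d}{\mathrm dt}\Gamma^N_n(A(t))=-(2+\kappa_{nn})\frac{\mathrm dA_n}{\mathrm dt}+\sum_{m\ne n}\kappa_{nm}\frac{\mathrm dA_m}{\mathrm dt},
\end{equation}
with the coefficients evaluated at $\Gamma^N(A(t))$. Moreover, points at which all $\Gamma_n^N$ are positive are interior points of $\cA_N$.

(ii) It suffices to consider $p=q_\eta$ with $\eta\in X_N$, $\eta_n=0$. In this case $\kappa_{nn}(p)=0$. If $A\in\cA_N$, the segment from $F_N(\eta)$ to $A$ lies in $\cA_N$. On it $\Gamma_n^N$ is nonnegative and starts from $0$, so its initial derivative is nonnegative. By \eqref{eq:ode} this is \eqref{eq:ineq}.

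Conversely, suppose that $A\in(0,\infty)^N\setminus\cA_N$ satisfies all these inequalities. At an interior point $A^0$ of $\cA_N$ each of them is strict. Let $A^*$ be the last point of $\cA_N$ on the segment from $A^0$ to $A$. As $A^*\ne A$, all the inequalities are strict at $A^*$. But $A^*$ is not an interior point, so $A^*=F_N(\eta)$ with $\eta_n=0$ for some $n\le N$. For this $n$ and $p=q_\eta$, \eqref{eq:ineq} is an equality at $A^*$. This is a contradiction.
\end{proof}

The next estimates are uniform in $N$.

\begin{lem}\label{lem:compare}
Let $A,\tilde A\in\cA_N$ and $n\le N$.
\begin{itemize}
\item[\rm(i)] If $A\le\tilde A$ and $A_n=\tilde A_n$, then $\Gamma_n^N(A)\le\Gamma_n^N(\tilde A)$.
\item[\rm(ii)] If $A_1,A_n,\tilde A_1,\tilde A_n\ge\delta>0$, then
\[
|\Gamma_n^N(A)-\Gamma_n^N(\tilde A)|\le C(n,\delta)\,\rho,\qquad
\rho:=\max_{m\le N}\frac{|A_m-\tilde A_m|}{\min(A_m,\tilde A_m)} .
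\]
\end{itemize}
\end{lem}

\begin{proof}
We apply \eqref{eq:ode} to $A(t)=(1-t)A+t\tilde A$. In case (i) the right hand side is nonnegative. In case (ii) we have $|\mathrm dA_m/\mathrm dt|\le\rho A_m(t)$. Since $(\cM A(t))_n>0$ by \eqref{eq:dom}, the right hand side of \eqref{eq:ode} is bounded in absolute value by
\[
\rho\Big((2+\kappa_{nn})A_n(t)+\sum_{m\ne n}\kappa_{nm}A_m(t)\Big)\le2\rho\,(2+\kappa_{nn})A_n(t)\le2n\pi^2(2+\kappa_{nn})\rho .
\]
Along the segment $\alpha_n\ge A_n(t)\ge\delta$, and $\gm_n$ is bounded in terms of $n$ and $\delta$ by Lemma \ref{lem:apriori}(ii). By \eqref{eq:dom}, so is $\kappa_{nn}$.
\end{proof}

We also record a sufficient condition that does not refer to finite gap data.

\begin{lem}\label{lem:suff}
Let $u_1,\dots,u_N$ be positive numbers with $u_n>\big(1-\frac1{2n+2}\big)\max_mu_m$ for all $n\le N$. Then $(n\pi^2e^{-u_n})_{n\le N}\in\cA_N$.
\end{lem}

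\begin{proof}
Put $A_n(t):=n\pi^2e^{-tu_n}$. The set of $t\ge0$ with $A(t)\in\cA_N$ is closed and contains $0$. Let $t_0$ be in this set and let $\Gamma$ be the analytic local inverse of $F_N$ which extends $\Gamma^N$ near $A(t_0)$. If $\Gamma_n(A(t_0))=0$, then $\kappa_{nn}=0$, and \eqref{eq:dom} together with $\alpha_n\ge A_n$ gives $\sum_{m\ne n}\kappa_{nm}A_m\le(2-\frac1{n+1})A_n$. Hence at $t_0$,
\[
\frac{\mathrm d}{\mathrm dt}\Gamma_n(A(t))=2A_nu_n-\sum_{m\ne n}\kappa_{nm}A_mu_m
\ge A_n\Big(2u_n-\Big(2-\frac1{n+1}\Big)\max_mu_m\Big)>0 .
\]
So $\Gamma(A(t))\in X_N$ for $t$ slightly larger than $t_0$. It follows that $A(t)\in\cA_N$ for all $t\ge0$, in particular for $t=1$.
\end{proof}

\section{Proofs of Theorem \ref{thm:char}, Theorem \ref{thm:unique} and Corollary \ref{cor:period}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $q\in L^2$ have gap lengths $\gm\in\ell^2_+$. Condition (C1) holds by Lemma \ref{lem:mono} and (C2) by \eqref{eq:asym}. Given $p$ and $n$ as in (C3), Proposition \ref{prop:finite}(ii) shows that $F_N(\gm^{[N]})$ satisfies \eqref{eq:ineq} for all large $N$. The inequality involves finitely many $A_m$, and $A_m(\gm^{[N]})\to A_m(\gm)$. This gives (C3).

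Conversely, assume (C1)--(C3). Taking $p=0$ in (C3), we see that $\beta_n:=n\pi^2-A_n\ge0$. Since $\beta_n+\beta_{n-1}=(2n-1)\pi^2-\alpha_n$, condition (C2) implies $(\beta_n)\in\ell^2$. By Proposition \ref{prop:finite}(ii), $(A_1,\dots,A_N)\in\cA_N$ for every $N$. Put
\[
\gm^N:=\Gamma^N(A_1,\dots,A_N)\in X_N .
\]
For $p=q_{\gm^N}$ and $n=N+1$ the right hand side of \eqref{eq:ineq} vanishes, so $A_{N+1}\le A_{N+1}(\gm^N)$. Thus $(A_1,\dots,A_{N+1})\le F_{N+1}(\gm^N)$, with equality in the first $N$ components. Lemma \ref{lem:compare}(i) yields
\begin{equation}\label{eq:decr}
\gm_n^{N+1}\le\gm_n^N,\qquad n\le N .
\end{equation}
In particular $\gm_n^\infty:=\lim_N\gm_n^N$ exists, and $0\le\gm_n^N\le\gm_n^n$ for all $N$. By Lemma \ref{lem:apriori}(i), $\gm_n^n\le3\beta_n$ as soon as $3\beta_n<1$. Hence $(\gm_n^n)_{n\ge1}\in\ell^2$, and by dominated convergence $\gm^N\to\gm^\infty$ in $\ell^2$. It follows that $A_n(\gm^\infty)=\lim_NA_n(\gm^N)=A_n$ for every $n$. So $q_{\gm^\infty}$ has the prescribed band lengths.

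Conditions (C1)--(C3) are preserved under convex combinations. Now let $A$ and $\tilde A$ satisfy them and let $\hat A$ be their termwise maximum. Then $\hat A$ satisfies (C1), and also (C2), since $0\le n\pi^2-\hat A_n\le\beta_n$. In \eqref{eq:ineq} we may assume by symmetry that $\hat A_n=A_n$. Replacing $A$ by $\hat A$ leaves the left hand side unchanged and does not decrease the right hand side. So $\hat A$ satisfies (C3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\gm\in\ell^2_+$ be the gap lengths of $q$. The numbers $A_m:=A_m(\gm)$ satisfy (C1)--(C3), so the preceding proof applies to them. Together with Proposition \ref{prop:finite}(i) it gives (i), the monotonicity \eqref{eq:decr}, and the convergence of $\gm^N$ in $\ell^2$ to some $\gm^\infty$. We have to show that $\gm^\infty=\gm$.

By Lemma \ref{lem:mono},
\[
0\le\frac{A_m(\gm^{[N]})-A_m}{A_m}\le\frac{\beta_m}{m\pi^2-\beta_m}.
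\]
The right hand side does not depend on $N$ and tends to zero as $m\to\infty$. For fixed $m$ the middle term tends to zero as $N\to\infty$. Hence its supremum $\rho_N$ over all $m$ tends to zero. Fix $n$, put $\delta:=\min(A_1,A_n)$, and apply Lemma \ref{lem:compare}(ii) to the points $(A_1,\dots,A_N)$ and $F_N(\gm^{[N]})$ of $\cA_N$. For $N\ge n$ we obtain
\[
|\gm_n^N-\gm_n|\le C(n,\delta)\rho_N\longrightarrow0 .
\]
This proves (ii). Since $\gm^N$ depends only on the band lengths of $q$, so does $\gm$. Band and gap lengths together determine the spectrum up to translation. Finally, (iii) follows from Lemma \ref{lem:compare}(ii), applied to the first $N$ alternating sums of $q$ and of $\tilde q$, by letting $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
If $q$ has period $L$, then $L^2q(Lx)$ has period $1$, and its band lengths are those of $q$ multiplied by $L^2$. By Theorem \ref{thm:unique}(i), the period $L$ is therefore admissible if and only if $L^2$ belongs to
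\[
T:=\{t>0:\ (tA_1,\dots,tA_N)\in\cA_N\}.
\]
If $T$ is not empty, then $A_1,\dots,A_N$ are positive. Conversely, let them be positive. By Proposition \ref{prop:finite}(i) and Lemma \ref{lem:mono}, $T$ is convex, bounded, and closed in $(0,\infty)$. As $t\to0$ the numbers $u_n:=\log(n\pi^2/(tA_n))$ tend to $+\infty$, while their differences stay fixed. So Lemma \ref{lem:suff} shows that $T$ contains all small $t>0$. Hence $T=(0,t_*]$ for some $t_*>0$.
\end{proof}

\appendix

\section{Appendix A: Counting zeros}\label{app:zeros}

The following lemma was used in the proof of Proposition \ref{prop:diff}.

\begin{lem}\label{lem:jensen}
Let $h$ be a nonconstant entire function with $h=O(|\lm|^{-3/2}E(\lm))$ as $|\lm|\to\infty$, and let $n\ge1$. Suppose that $h'$ has distinct zeros $\sigma_m$, $m\ge1$, $m\ne n,n+1$, with $|\sigma_m|\le m^2\pi^2+C$. Then these zeros are simple and $h'$ has no others.
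\end{lem}

\begin{proof}
For large $|\lm|$, the function $\log E$ varies by $O(1)$ on the disc of radius $|\lm|^{1/2}$ around $\lm$. So Cauchy's estimate gives $h'=O(|\lm|^{-2}E)$. The mean value of $\log E$ on $|\lm|=r$ is $\frac2\pi\sqrt r$. For $r=M^2\pi^2$, Jensen's formula therefore yields
\begin{equation}\label{eq:jensen}
\sum_{h'(\sigma)=0}\log^+\frac r{\max(1,|\sigma|)}\le2M-4\log M+O(1),
\end{equation}
where zeros are counted with multiplicity. By Stirling's formula the zeros $\sigma_m$, each counted once, contribute at least
\[
\sum_{\substack{1\le m\le M\\ m\ne n,n+1}}\log\frac{M^2}{m^2}-O(1)=2M-5\log M-O(1).
\]
One more zero would add $2\log M-O(1)$. For large $M$ this contradicts \eqref{eq:jensen}.
\end{proof}

\section{Appendix B: From local to global convexity}\label{app:convex}

We need only a simple case of the principle studied in \cite{BK}, and we give its proof.

\begin{lem}\label{lem:TN}
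Let $X\subset\R^N$ be closed and convex, let $\Omega\subset\R^N$ be open and convex, and let $F:\R^N\to\R^N$ be a smooth map that restricts to a proper map $X\to\Omega$. Suppose that every point of $X$ has an open neighborhood $U$ in $\R^N$ which $F$ maps diffeomorphically onto an open set, with $F(U\cap X)$ convex. Then $F$ is a homeomorphism of $X$ onto a convex, relatively closed subset of $\Omega$.
\end{lem}

\begin{proof}
Let $x_0,x_1\in X$ and let $K\subset\Omega$ be the convex hull of the image of the segment $[x_0,x_1]$. Both $K$ and $Y:=X\cap F^{-1}(K)$ are compact, and $Y$ contains that segment. On $Y$ the differential of $F$ and its inverse are bounded. So for Lipschitz paths $c$ in $Y$ the speeds of $c$ and of $F\circ c$ are comparable. By the Arzel\`a--Ascoli theorem and the lower semicontinuity of length, there is such a path $c$ from $x_0$ to $x_1$ for which the length $\ell$ of $F\circ c$ is minimal. Parametrize it by the arc length of $F\circ c$.

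Every sufficiently short subarc of $c$ lies in one of the sets $U$. Since $F(U\cap X)\cap K$ is convex, the chord joining the images of its endpoints lifts to a path in $U\cap Y$ with the same endpoints. By minimality the image of the subarc is this chord. Hence $F\circ c$ is locally affine, and therefore affine.

It follows that the segment from $F(x_0)$ to $F(x_1)$ lies in $F(X)$ and has length $\ell$. If $F(x_0)=F(x_1)$, then $\ell=0$ and $x_0=x_1$. Thus $F$ is injective on $X$ and has convex image. A proper map into $\Omega$ is closed, which gives the remaining assertions.
\end{proof}

\end{document}
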